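\documentclass[reqno,12pt]{amsart}

\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{amsthm}

\theoremstyle{plain}

 \newtheorem{theorem}{Theorem}
 \newtheorem{cor}[theorem]{Corollary}
 \newtheorem{lemma}[theorem]{Lemma}

\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\ran}{ran}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Semiprojectivity of polynomial norm relations and Olsen's questions}
\author{Claude}
\date{Autonomous unpublished manuscript}


\maketitle

\begin{abstract}
Let $p$ be a polynomial in one variable. We show that the relation $p(x)=0$, $\|x\|\le C$, combined with any family of inequalities $\|q(x)\|\le c_q$, has a semiprojective and residually finite-dimensional universal $C^*$-algebra. The same holds for the relation $\|p(x)\|\le c$, $\|x\|\le C$ for all but finitely many $c$, and exceptional values do occur. We also answer two questions of C.~Olsen. Every operator $T$ has a compact perturbation with $\|p(T+K)\|=\|p(T)\|_e$, but in general one $K$ cannot serve two polynomials.
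\end{abstract}

\section*{Introduction}

Suppose that an element of a quotient $C^*$-algebra $A/I$ satisfies some polynomial equations and norm inequalities. One would like to find a preimage which satisfies them too. If the relations bound the norm of the element, they have a universal $C^*$-algebra $D$, and the problem becomes a question about $D$ (see \cite{Blackadar}, \cite{Loring}).

The algebra $D$ is {\it semiprojective} if, for every increasing chain of ideals $I_n$ of a $C^*$-algebra $A$, each $*$-homomorphism $D\to A/\overline{\bigcup I_n}$ lifts to some $A/I_n$. It is {\it weakly semiprojective} if each $*$-homomorphism $D\to\prod A_n/\bigoplus A_n$ lifts to $\prod A_n$. It is {\it residually finite-dimensional} (RFD) if its finite-dimensional representations separate points.

Shulman \cite{Sh} proved that the relation
$$p(x)=0,\qquad \|x\|\le C$$
defines a semiprojective algebra when the roots of $p$ are all multiple, or all real and simple. Loring and Shulman \cite{LSalg} removed the restriction on the roots, and showed that the algebra is always RFD. For nilpotent variables they were also able to add homogeneous norm conditions \cite{LSnil}.

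We go beyond these results in two directions. First, {\it any} family of conditions $\|q(x)\|\le c_q$, with $q$ polynomials, may be added to the relation (Theorem \ref{algebraic}). Second, $x$ need not be algebraic. For nonconstant $p$ and $C>0$ the relation
$$\|p(x)\|\le c,\qquad \|x\|\le C$$
defines a semiprojective RFD algebra for all $c$ outside an explicit finite set (Theorem \ref{soft}). Some exceptions are necessary, since for $p(z)=1-z^4$ and $c=1$ the algebra is not even weakly semiprojective (Theorem \ref{notsemi}).

These problems are tied to two questions of Olsen \cite{OlsenPerturb}. Let $T\in B(H)$, and let $\|\cdot\|_e$ be the essential norm.

1) Given a polynomial $p$, is $\|p(T+K)\|=\|p(T)\|_e$ for some compact $K$?

2) Is there one $K$ which does this for every $p$?

\noindent The first question was known to have a positive answer when $p(T)$ is compact \cite{OlsenAlg}, and in that case one can also have $\|T+K\|=\|T\|_e$ \cite{Sh}, \cite{LSalg}. It was also known for monomials \cite{AP}, \cite{Muller1}, \cite{Muller2}, and when the essential spectral radius of $p(T)$ is less than $\|p(T)\|_e$ \cite{LSrad}. In \cite{LSrad} it is further shown that $\inf_K\|p(T+K)\|=\|p(T)\|_e$ for all $T$ and $p$. Smith and Ward \cite{SW} refuted an analogue of the second question, for an ideal in a block-diagonal algebra and an infinite set of polynomials.

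We settle both questions. The answer to the first is positive for all $T$ and $p$ (Theorem \ref{olsen1}). The answer to the second is positive for polynomially compact operators (Corollary \ref{polcomp}). In general it is negative, already for the two polynomials $1-z^3$ and $1-z^3-z^4$ (Theorem \ref{olsen2}).

Theorem \ref{olsen1} also gives $\|T+K\|=\|T\|_e$, except when the essential spectrum of $T$ contains one of finitely many ``singular'' points of the circle $|z|=\|T\|_e$. We do not know whether this exception is needed.

\section{Preliminary results and constructions}

All $C^*$-algebras and homomorphisms are unital, which makes no difference for semiprojectivity \cite{Loring}. The Hilbert space $H$ is separable and infinite-dimensional, and $Q(H)$ is its Calkin algebra. We write $\dot X$ for the image of $X\in A$ in $A/I$, $r(X)$ for the spectral radius, and $X>0$ if $X$ is positive and invertible. An operator is accretive if its real part is nonnegative. We say that {\it projections lift} from $A/I$ if each finite family of projections with sum $1$ in $A/I$ is the image of such a family in $A$.

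We need three known results.

\begin{theorem}[\cite{Hadwin}; see also \cite{Sh}]\label{hadwin}
Let $x\in A/I$ and $p(x)=0$, $p\ne0$. There is a finite family of projections with sum $1$ in $A/I$, depending only on $x$, such that if this family lifts to projections with sum $1$, then $x$ has a lift $X$ with $p(X)=0$.
\end{theorem}

\begin{theorem}[{\cite[Theorem 1]{LSrad}}]\label{radius}
If $a_1,\dots,a_n\in A$ commute and $\eps>0$, then there is an invertible $g\in 1+I$ with $\|ga_jg^{-1}\|\le\max\{r(a_j),\|\dot a_j\|\}+\eps$ for all $j$.
\end{theorem}

\begin{theorem}[\cite{Voiculescu}]\label{voic}
Let $T\in B(H)$ have image $t\in Q(H)$, and let $\pi$ be a representation of $C^*(1,t)$ on a separable space. Then $T\oplus\pi(t)$ is unitarily equivalent to a compact perturbation of $T$.
\end{theorem}

We will check the following two properties for a solution $x\in A/I$ of given relations.

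\smallskip
(L1) If $I=\overline{\bigcup I_n}$ with $I_n$ increasing, then $x$ lifts to a solution in some $A/I_n$.

(L2) If projections lift from $A/I$, then $x$ lifts to a solution in $A$.
\smallskip

If all solutions have property (L1), the universal algebra $D$ is semiprojective. Property (L2) applies to $Q(H)$. It also implies that $D$ is RFD, by the following argument from \cite{Sh}. The $*$-strongly convergent sequences in $\prod M_n$ form a $C^*$-algebra which maps onto $B(\ell^2)$. Projections lift from this quotient, because a family with sum $1$ is unitarily equivalent to a diagonal one and all unitaries in $B(\ell^2)$ are exponentials. A lift of a faithful representation of $D$ embeds $D$ in $\prod M_n$.

\medskip

Let $\mathcal F$ be a compact subset of a finite-dimensional space of self-adjoint noncommutative polynomials in $X,X^*$ with coefficients in $A$. They can be evaluated in $A$ and in $A/I$. Call $X$ a {\it solution} if $F(X)\ge0$ for all $F\in\mathcal F$, and a {\it strict solution} if $F(X)>0$ for all $F\in\mathcal F$. The strict solutions form an open set. The next lemma uses the gluing technique of Arveson \cite{Arveson}; compare the homotopy lifting in \cite{ShHom}.

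\begin{lemma}\label{path}
Let $x:[0,1]\to A/I$ be continuous, with $x(s)$ a strict solution for $s>0$. If $x(1)$ lifts to a strict solution, then $x(0)$ lifts to a solution.
\end{lemma}

\begin{proof}
For $0\le e\le1$ in $I$ put
$$\Gamma_e(Y,X)=e^{1/2}Ye^{1/2}+(1-e)^{1/2}X(1-e)^{1/2}.$$
This is a lift of $\dot X$, and $\Gamma_e:A\oplus A\to A$ is a linear contraction.

Suppose that $Y$ and all points of the segment $[\dot Y,\dot X]$ are strict. We claim that $\Gamma_e(Y,X)$ is eventually strict as $e$ runs through a quasicentral approximate unit. In the algebra of bounded nets modulo null nets, this unit is an element $e$ which commutes with $A$ and satisfies $(1-e)I=0$. An irreducible representation of $C^*(A,e)$ sends $e$ to a scalar $\tau$, and it agrees on $\Gamma_e(Y,X)$ and $\tau Y+(1-\tau)X$. Either $\tau=1$ or the representation kills $I$. So $F(\Gamma_e(Y,X))\ge\delta$ for some $\delta>0$ and all $F\in\mathcal F$, and the claim follows by compactness of $\mathcal F$.

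Choose $1=s_0>s_1>\dots\to0$ so that the segments $[x(s_n),x(s_{n+1})]$ consist of strict solutions. Choose lifts $X_n$ of $x(s_n)$ which converge to some $X$, with $X_0$ strict. Put $Y_0=X_0$, $k_N=Y_N-X_N\in I$ and $Y_{n+1}=\Gamma_{e_n}(Y_n,X_{n+1})$. Here $e_n$ is chosen so that $Y_{n+1}$ is strict and
$$\|\Gamma_{e_n}(X+k_N,X)-(X+k_N)\|\le2^{-n},\qquad N\le n.$$
For $n\ge N$ we get
$$\|Y_{n+1}-X-k_N\|\le\max\{\|Y_n-X-k_N\|,\|X_{n+1}-X\|\}+2^{-n}.$$
Hence $\|Y_n-X-k_N\|\le\sup_{j\ge N}\|X_j-X\|+2^{1-N}$. So $(Y_n)$ is Cauchy, and its limit is a solution which lifts $x(0)$.
\end{proof}

For the rest of this section $p$ is a nonconstant polynomial, and we consider the relation
\begin{equation}\label{R}
\|x\|\le1,\qquad\|p(x)\|\le1 .
\end{equation}
It is given by $F_1(x)=1-x^*x$ and $F_2(x)=1-p(x)^*p(x)$. A solution is {\it accessible} if it is the limit, as $s\to0$, of a continuous path of strict solutions defined for $0<s\le1$.

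\begin{lemma}\label{access}
An accessible solution of \eqref{R} has properties {\rm(L1)} and {\rm(L2)}.
\end{lemma}

\begin{proof}
By Lemma \ref{path} it is enough to find a strict lift of a strict solution $x$. In the situation of (L1), any lift of $x$ becomes strict in $A/I_n$ for large $n$.

Suppose that projections lift. The components of $\Omega=\{z:|z|<1,\ |p(z)|<1\}$ are simply connected. Let $\Omega_1,\dots,\Omega_n$ be those which meet $\sigma(x)$, let $e_j$ be the corresponding Riesz idempotents of $x$, and let $f_j$ map $\Omega_j$ conformally onto the unit disc. Put $y=\sum f_j(x)e_j$, take $r(y)<\rho<1$, and let
$$P=\sum_j\sum_{l\ge0}\rho^{-2l}(y^le_j)^*y^le_j>0 .$$
Conjugation by $P^{1/2}$ turns the $e_j$ into projections, and $y$ into an element of norm at most $\rho$ which commutes with them. Lift these projections, lift the diagonal blocks of this element without increasing their norms, and apply $f_j^{-1}$ to the $j$-th block. Conjugating back by an invertible lift of $P^{1/2}$, we obtain a lift $X$ of $x$ with $\sigma(X)\subset\Omega$. Now apply Theorem \ref{radius} to $X$ and $p(X)$.
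\end{proof}

We look for strict solutions by the method of Lagrange multipliers. Let $x\in D$ be a solution of \eqref{R} and $a=p(x)$. Write $\partial p_x(Z)$ for the derivative of $p(x+sZ)$ at $s=0$. A pair $(\omega_1,\omega_2)$ of positive functionals on $D$ is {\it stationary at $x$} if $\omega_i(F_i(x))=0$ for $i=1,2$ and
\begin{equation}\label{stat}
\omega_1(x^*Z)+\omega_2(a^*\partial p_x(Z))=0,\qquad Z\in D.
\end{equation}
Call $\lambda\in\mathbb C$ {\it singular} if $|\lambda|=|p(\lambda)|=1$ and $\lambda p'(\lambda)/p(\lambda)\in(-\infty,0]$. Put
$$W=\{p(\mu):|\mu|\le1,\ p'(\mu)=0,\ |p(\mu)|=1\},\qquad \Delta=\prod_{w\in W}(p-w).$$

We will often use the fact that a contraction and its adjoint have the same fixed vectors. It implies that, in any representation, the eigenspace of $a$ for a unimodular eigenvalue reduces $x$.

\begin{lemma}\label{stationary}
Let $(\omega_1,\omega_2)$ be stationary at $x$, and suppose that $\sigma(x)$ contains no singular point. Then $\omega_1=0$ and $\omega_2(\Delta(x)^*\Delta(x))=0$.
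\end{lemma}

\begin{proof}
We may assume that $D=C^*(1,x)$. Taking $Z=Vx-xV$ in \eqref{stat} gives
\begin{equation}\label{inv}
\omega_1(x^*Vx-V)+\omega_2(a^*Va-V)=0,\qquad V\in D.
\end{equation}
For $V=x^{*n}x^n$ both terms are nonpositive. For $V=x^nx^{*n}$ both are nonnegative: we have $aVa^*\le V$, so $\omega_2(V)=\omega_2(a^*aVa^*a)\le\omega_2(a^*Va)$, and likewise for $\omega_1$. Thus the terms vanish, and by induction $\omega_1(x^{*n}x^n)=\omega_1(x^nx^{*n})=\omega_1(1)$ for all $n$.

So $\omega_1$ is supported by the central projection $e\in D^{**}$ onto the unitary part of $x$. The functionals $\omega_i(e\,\cdot)$ are measures $\nu_i$ on the intersection of $\sigma(x)$ with the unit circle, and $|p|=1$ holds $\nu_2$-almost everywhere. By \eqref{stat}, extended to $D^{**}$, we have $\nu_1=-z\overline pp'\,\nu_2$. Hence $\nu_2$ is concentrated on singular points. So $\nu_2=\nu_1=0$ and $\omega_1=0$.

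Let $\xi$ be the GNS vector of $\omega=\omega_2$. By \eqref{inv}, $\omega(a^*Va)=\omega(V)$. In particular $a^{*n}a^n\xi=\xi$, and so $\omega(a^nVa^{*n})=\omega(V)$ as well. It follows that $a\,a^{*(n+1)}\xi=a^{*n}\xi$, and that for every polynomial $q$
$$\|aq(x)a^{*n}\xi\|=\|q(x)\xi\|=\|q(x)a^{*n}\xi\|.$$
Thus the vectors $q(x)a^{*n}\xi$ form an $x$-invariant linear space, and $a$ is unitary on its closure. On this closure $a^*$ is the inverse of $a$, so it commutes with $x$. For $g$ holomorphic near the closed unit disc, \eqref{stat} with $Z=g(x)a^{*n}$ now gives
$$\langle p'(x)g(x)a^{*n}\xi,a\xi\rangle=0.$$
Let $\Delta_0(y)=\prod(y-p(\mu))$, the product being over the zeros $\mu$ of $p'$ in the closed unit disc, with multiplicities. Taking $g=p^l\,(\Delta_0\circ p)/p'$ and varying $l$ and $n$, we see that the spectral measure of $a$ at $\xi$ is concentrated on the zeros of $\Delta_0$. Those on the unit circle form the set $W$.
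\end{proof}

\begin{lemma}\label{second}
Let $x_s\in D$, $0<s\le1$, be a continuous path of solutions of \eqref{R}. Let $\Phi_{1,s},\Phi_{2,s}$ be continuous paths of self-adjoint elements such that $\omega_1(\Phi_{1,s})+\omega_2(\Phi_{2,s})>0$ for every nonzero pair stationary at $x_s$. Let $y_s(\kappa)$ be defined and continuous near $(0,1]\times\{0\}$ for $\kappa\ge0$, with $y_s(0)=x_s$ and
\begin{equation}\label{gain}
F_i(y_s(\kappa))\ge\tfrac12F_i(x_s)+\kappa^2\Phi_{i,s}-o(\kappa^2),\qquad i=1,2,
\end{equation}
locally uniformly in $s$. Then there is a continuous path of strict solutions $x_s'$ with $\|x_s'-x_s\|\le s$.
\end{lemma}

\begin{proof}
Fix $s$, and let $F_i'$ be the real derivative of $F_i$ at $x_s$. There are $M\ge0$ and $Z\in D$ such that
\begin{equation}\label{slater}
MF_i(x_s)+F_i'(Z)+\Phi_{i,s}>0,\qquad i=1,2 .
\end{equation}
Otherwise the Hahn--Banach theorem would separate the convex set of these pairs from the open cone of positive invertible pairs. This would give a nonzero stationary pair with $\omega_1(\Phi_{1,s})+\omega_2(\Phi_{2,s})\le0$.

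Condition \eqref{slater} is open in $s$ and convex in $(M,Z)$. By a partition of unity we can take $M$ and $Z$ continuous in $s$. For small $\kappa$,
$$F_i(y_s(\kappa)+\kappa^2Z)\ge\kappa^2\big(MF_i(x_s)+F_i'(Z)+\Phi_{i,s}\big)-o(\kappa^2).$$
Put $x_s'=y_s(\kappa)+\kappa^2Z$, where $\kappa=\kappa(s)>0$ is continuous and small enough.
\end{proof}

The last two lemmas deal with the case $W\ne\emptyset$. Fix a solution $t$ of \eqref{R} whose spectrum contains no singular point. Let $\Sigma$ be the set of zeros of $\Delta$. For $\mu\in\Sigma$ let $k_\mu$ be its multiplicity and $m_\mu=(z-\mu)^{k_\mu}$. Let $\varphi_\mu$ be a polynomial congruent to $1$ modulo $m_\mu$ and to $0$ modulo all other $m_\nu$. Let $\mathcal J$ be the closed ideal of $C^*(1,t)$ generated by $\Delta(t)$. Call $\mu\in\Sigma$ {\it free} if
\begin{equation}\label{free}
\partial p_t(Z_\mu)-\varphi_\mu(t)\in\mathcal J\quad\text{for some }Z_\mu\in C^*(1,t).
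\end{equation}
This is modelled on Higman's criterion for projective modules. The proof below also uses standard ideas on approximating nilpotents by operators similar to Jordan operators, see \cite{Herrero}. We write $J_n$ for the nilpotent Jordan block of size $n$.

\begin{lemma}\label{nonfree}
Suppose that $\lambda\in\Sigma$ is not free, and let $k=k_\lambda$, $w=p(\lambda)$. Then $k\ge2$. Moreover, there are a representation $\pi$ of $C^*(1,t)$ on a separable space $L=\mathbb C^{k-1}\oplus L'$, an operator $N'$ on $L'$ with $p(N')=w$, and a continuous path of invertible operators $G_s$, $0<s\le1$, such that the operators
$$N_s=G_s\big((\lambda+J_{k-1})\oplus N'\big)G_s^{-1}$$
satisfy $\|N_s\|<1$ and $N_s\to\pi(t)$ as $s\to0$.
\end{lemma}

\begin{proof}
We first work in $D_0=C^*(1,t)/\mathcal J$. Here $e=\varphi_\lambda(t)$ is a nonzero idempotent, and $n=(t-\lambda)e$ satisfies $n^k=0$. Let $e'\in D_0$ be the range projection of $e$. The map $y\mapsto ye'$ is an algebra isomorphism of $eD_0e$ onto $e'D_0e'$. Put $n'=ne'$.

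Suppose that $n'^*n'+n'^{\,k-1}(n'^*)^{k-1}$ is invertible in $e'D_0e'$, as it is for $k=1$. The two summands are orthogonal, so $e=\alpha n+n^{k-1}\beta$ for some $\alpha,\beta\in eD_0e$. Put $\Psi(Z)=\sum_{j<k}n^jZn^{k-1-j}$. Then $\Psi(\beta)$ commutes with $n$ and has the form $e+\gamma n$. Hence $(\gamma n)^k=\gamma^kn^k=0$, and $\Psi(\beta)$ is invertible in $eD_0e$. Write $p-w=m_\lambda g$. On $eD_0e$ we have $\partial p_t(Z)=\Psi(Z)g(t)$, and $g(t)e$ is invertible there. So $Z=\beta\Psi(\beta)^{-1}(g(t)e)^{-1}$ solves $\partial p_t(Z)=e$. This contradicts the assumption.

Therefore $k\ge2$, and there are an irreducible representation $\pi_0$ of $D_0$ and a unit vector $\xi\in\ran\pi_0(e)$ with $n_0\xi=(n_0^*)^{k-1}\xi=0$. Here $n_0$ is the restriction of $\pi_0(t)-\lambda$ to $\ran\pi_0(e)$. By irreducibility $p(\pi_0(t))=w$. If $\pi_0(t)$ had a unimodular eigenvalue, it would be the scalar $\lambda$, and $\lambda$ would be a singular point in $\sigma(t)$. Hence $r(\pi_0(t))<1$.

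Write $X\leadsto Y$ if $G_sXG_s^{-1}\to Y$ along some continuous path of invertible operators. This relation is transitive and respects direct sums.

With respect to the spaces $L_i=\ker n_0^i\ominus\ker n_0^{i-1}$, $1\le i\le k$, the operator $n_0$ is strictly upper triangular. Its superdiagonal entries $B_i=V_i|B_i|:L_{i+1}\to L_i$ are injective. The vector $\xi\in L_1$ is orthogonal to the range of $B_1\cdots B_{k-1}$, so one of the isometries $V_j$, $j<k$, is not onto. Let $V$ be the operator with superdiagonal entries $V_i$ and no others. It is an orthogonal sum of Jordan blocks of size at most $k$, and $J_j$ is among them. Put
$$n_s=n_0+sV,\qquad \Pi=1-VV^*,\qquad E_s=\sum_{l<k}n_s^l\,\Pi\, V^{*l}.$$
The operator $E_s$ is upper triangular. Its diagonal entries satisfy $E^{(k)}=1$ and $E^{(i)}=\Pi|_{L_i}+V_i(|B_i|+s)E^{(i+1)}V_i^*$, so it is invertible for $s>0$. Also $\Pi V=0$, and $1-V^*V$ is the projection onto $L_1$, which gives $E_sV=n_sE_s$. Thus $V\leadsto n_0$.

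Next let $U=J_{j(k-1)}$. Then $U^j$ is a sum of $j$ copies of $J_{k-1}$, and $U^{k-1}$ is a sum of $k-1$ copies of $J_j$. We have
$$U^{k-1}+sU^j=\big(U(s+U^{k-1-j})^{1/j}\big)^j,$$
and the matrix in brackets is similar to $U$, continuously in $s>0$. So $U^j\leadsto U^{k-1}$.

Let $\pi$ be the sum of $k-1$ copies of $\pi_0$. We have shown that $(\lambda+J_{k-1})\oplus N'\leadsto\pi(t)$, where $N'$ collects the remaining Jordan blocks and the Riesz summands at the other eigenvalues. In particular $p(N')=w$. Finally, let $P_s=1+s\sum_{l\ge0}\pi(t)^{*l}\pi(t)^l$. Then $P_s\to1$ and $\|P_s^{1/2}\pi(t)P_s^{-1/2}\|<1$. Replacing $G_s$ by $P_s^{1/2}G_{s'}$, with $s'=s'(s)$ continuous and small, we get $\|N_s\|<1$.
\end{proof}

For $\lambda\in\Sigma$ put $k=k_\lambda$, $m=m_\lambda$ and $b=1-p/p(\lambda)$. Let $h$ be a conformal map near $\lambda$ with $h^k=b$, and let $\mathcal L=\{z:|p(z)|\le1\}\supset\sigma(t)$. The next lemma produces a small element which imitates $h(t)$ near $\lambda$.

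\begin{lemma}\label{shrink}
Let $\sigma,\eps\in(0,1)$. For all sufficiently large $R$ (locally uniformly in $\sigma,\eps$) there are a function $\tilde h$ holomorphic near $\mathcal L$ and an element $S>0$ of $C^*(1,t)$, both continuous in $(\sigma,\eps,R)$, with the following properties. Put $\tilde b=\tilde h^k$ and $\tau=S\tilde h(t)S^{-1}$.

{\rm(i)} On $\mathcal L$ we have $|\tilde h|<\sigma$, and $\tilde b/m$ is holomorphic without zeros. Near $\lambda$ we have $\tilde h\equiv h-\frac{2\eps}{k}h^{k+1}$ modulo $m^2$.

{\rm(ii)} $\|\tau\|\le\sigma$ and $\|1-(1+2\eps)\tau^k\|\le1$.

{\rm(iii)} $\|S^{-1}\|\le C_\sigma$, and in every representation $\|S\eta\|\le C_\sigma\|\eta\|$ whenever $m(t)\eta=0$. The constant $C_\sigma$ is continuous in $\sigma$ and independent of $\eps$ and $R$.
\end{lemma}

\begin{proof}
Let $q=b/m$, and choose polynomials $\theta,g$ with $\theta q=1+gm^2$. We identify functions with their values at $t$ in a faithful representation. Since $q$ and $m$ are coprime, $P_0=q^*q+m^*m>0$. Put $\langle\xi,\eta\rangle_0=\langle P_0\xi,\eta\rangle$. As $\|1-b\|\le1$, we have $2\re b\ge b^*b$. So for $\xi=m\eta$
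\begin{equation}\label{theta}
\begin{aligned}
\re\langle\theta\eta,\xi\rangle_0&=\re\langle\eta,b\eta\rangle+\re\langle gm\xi,q\xi\rangle+\re\langle\theta\xi,m\xi\rangle\\
&\ge\tfrac12\|\xi\|_0^2-C_1\|m\xi\|_0\|\xi\|_0 .
\end{aligned}
\end{equation}
This estimate and those below also hold, with uniform constants, when $t$ is replaced by a scalar $z\in\mathcal L$. In particular $\re(\theta/m)$ is bounded below on $\mathcal L\setminus\{\lambda\}$, and $\theta(\lambda)\ne0$. So for large $R$ the function
$$B=\frac{m}{m+R^{-2}\theta}$$
is holomorphic near $\mathcal L$. Applying \eqref{theta} to $(m+R^{-2}\theta)^{-1}\xi$ in place of $\eta$, we get $\re\langle\xi,B\xi\rangle_0\ge\frac12\|B\xi\|_0^2$ for all $\xi$ and large $R$. Also $\|m\xi\|_0\le C_2\|B\xi\|_0$, with $C_2$ independent of $R$.

Put $u=\theta+(2\eps+RB)m$. If $R\ge(C_1C_2)^2/\eps$ and $\xi=m\eta$, it follows that
\begin{equation}\label{uest}
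\re\langle u\eta,\xi\rangle_0\ge(\tfrac12+\eps)\|\xi\|_0^2+\tfrac R4\|B\xi\|_0^2 .
\end{equation}
Thus $u$ has no zeros on $\mathcal L$, and we define $\tilde b=m/u$. At points of $\mathcal L$ where $|B|\ge\frac12$, \eqref{uest} gives $|\tilde b|\le16/R$. At points other than $\lambda$ where $|B|<\frac12$ we have $|\theta/m|>R^2$, so $|u/m|\ge R^2-2-R/2$. Hence $|\tilde b|\le16/R<\sigma^k$ on $\mathcal L$ for large $R$.

The sets $\{|p|<1+\delta\}$ have simply connected components, so $u$ has a holomorphic $k$-th root near $\mathcal L$. Put $\tilde h=(z-\lambda)u^{-1/k}$, choosing the branches continuously in the parameters and so that $\tilde h/h\to1$ at $\lambda$. Near $\lambda$ we have $1/\tilde b=1/b+2\eps+O(m)$, and (i) follows.

As in Rota's theorem, let
$$S^2=\sum_{l\ge0}\sigma^{-2l}\tilde h(t)^{*l}P_0\tilde h(t)^l .$$
Then $\|\tau\|\le\sigma$. By \eqref{uest}, $\re\langle\eta,\tilde b\eta\rangle_0\ge(\frac12+\eps)\|\tilde b\eta\|_0^2$ for all $\eta$. Since $\tilde h$ commutes with $\tilde b$, the same holds for the inner product given by $S^2$. This is the second inequality in (ii).

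Finally $S^2\ge P_0$. On $\ker m(t)$ the operator $\tilde h(t)$ is nilpotent of order at most $k$ and does not depend on the parameters. This gives (iii).
\end{proof}

\section{Main results}

\begin{theorem}\label{algebraic}
Let $p\ne0$ be a polynomial, let $\mathcal Q$ be any set of polynomials containing $z$, and let $c_q\ge0$ for $q\in\mathcal Q$. Every solution of
$$p(x)=0,\qquad\|q(x)\|\le c_q\quad(q\in\mathcal Q)$$
has properties {\rm(L1)} and {\rm(L2)}. In particular the universal $C^*$-algebra of these relations is semiprojective and RFD.
\end{theorem}

\begin{proof}
Let $\mathfrak A$ be the finite-dimensional algebra of polynomials in the generator of the universal $C^*$-algebra. Solutions correspond to contractive homomorphisms of $\mathfrak A$. Let $\phi:\mathfrak A\to A/I$ be one.

The minimal projections $f_j$ of $\mathfrak A$ have sum $1$, and $\mathfrak A$ is the $\ell^\infty$-sum of the algebras $f_j\mathfrak A$. The $\phi(f_j)$ are contractive idempotents, hence projections. In each corner $\phi(f_j)(A/I)\phi(f_j)$ take the family of projections which Theorem \ref{hadwin} associates with the image of the generator of $f_j\mathfrak A$. Together they form a finite family with sum $1$. It lifts to some $A/I_n$ in the situation of (L1) \cite{Blackadar}, and to $A$ in that of (L2). Passing to corners, we may therefore assume that $\mathfrak A$ has no nontrivial projections and that $\phi$ lifts to a homomorphism $\psi:\mathfrak A\to A$. We have to make $\psi$ contractive.

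Fix a character $\chi$ of $\mathfrak A$, and let $\mathcal S$ be the unit ball of $\ker\chi$. Suppose that $\chi'(a)=1$ for some $a\in\mathcal S$ and some character $\chi'$. A limit point of the averages of $a,a^2,\dots,a^n$ is then a contractive idempotent $e$ with $\chi'(e)=1$ and $\chi(e)=0$, which is impossible. By compactness, $\max_{a\in\mathcal S}r(a)<1$.

Let $E_j$ be the spectral idempotents and $N$ the nilpotent part of the image under $\psi$ of the generator. Put
$$P_0=\sum_{j,l}\eta^{-2l}(N^lE_j)^*N^lE_j>0.$$
After conjugation by $P_0^{1/2}$ the $E_j$ are projections and $\|N\|\le\eta$. Each $\psi(a)$, $a\in\mathcal S$, has the form $\sum_j(\chi_j(a)+\sum_{l\ge1}c_{jl}(a)N^l)E_j$, where the $\chi_j$ are characters and the coefficients $c_{jl}(a)$ are bounded. So for small $\eta$ there is $\delta>0$ with $P_0-\psi(a)^*P_0\psi(a)\ge\delta$ for all $a\in\mathcal S$.

Consider the inequalities
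$$P\ge\tfrac12,\qquad P-\psi(a)^*P\psi(a)\ge0\quad(a\in\mathcal S)$$
in the unknown $P=\re X$. In $A/I$ the element $1+s\dot P_0$ is a strict solution for every $s>0$. For large $s$ its lift $1+sP_0$ is strict too. By Lemma \ref{path} there is a solution $P$ with $\dot P=1$. Then $\psi'=P^{1/2}\psi(\cdot)P^{-1/2}$ lifts $\phi$ and is contractive on $\ker\chi$.

Let $a\in\mathfrak A$ with $\|a\|<1$, and let $f$ be an automorphism of the unit disc with $f(\chi(a))=0$. By von Neumann's inequality $f(a)\in\mathcal S$, and $\psi'(a)=f^{-1}(\psi'(f(a)))$ is a contraction.
\end{proof}

\begin{cor}\label{polcomp}
If $T\in B(H)$ is polynomially compact, then there is a compact $K$ such that $\|q(T+K)\|=\|q(T)\|_e$ for all polynomials $q$.
\end{cor}

\begin{proof}
Apply (L2) in $Q(H)$, with $c_q=\|q(T)\|_e$ for all $q$.
\end{proof}

For a nonconstant polynomial $p$ and $C>0$, let $E(p,C)$ be the set of the numbers $|p(\lambda)|$ such that either $|\lambda|\le C$ and $p'(\lambda)=0$, or $|\lambda|=C$ and $\lambda p'(\lambda)\overline{p(\lambda)}\in(-\infty,0]$. Points of the second kind are critical points of $|p|^2$ on the circle $|z|=C$. So $E(p,C)$ is finite.

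\begin{theorem}\label{soft}
If $c=0$, or if $c>0$ and $c\notin E(p,C)$, then the universal $C^*$-algebra of the relation $\|p(x)\|\le c$, $\|x\|\le C$ is semiprojective and RFD.
\end{theorem}

\begin{proof}
The case $c=0$ is contained in Theorem \ref{algebraic}. Otherwise we rescale to $c=C=1$. Then there are no singular points, and $\Delta=1$. By Lemma \ref{stationary} no solution $x$ has a nonzero stationary pair. Lemma \ref{second}, with $y_s(\kappa)=x$ and $\Phi_{i,s}=0$, shows that $x$ is accessible. It remains to use Lemma \ref{access}.
\end{proof}

\begin{theorem}\label{notsemi}
For every $C>0$ the universal $C^*$-algebra of the relation $\|1-x^4\|\le1$, $\|x\|\le C$ is not weakly semiprojective.
\end{theorem}

\begin{proof}
We take $C\ge5$; for smaller $C$ multiply the matrices $X_n$ below by $C/5$. Let $H_n$ have an orthonormal basis $e_v$ indexed by the words in the letters $1,2$ of length $|v|\le n$. For $i=1,2$ put $T_ie_v=e_{iv}$ if $|v|<n$, and $T_ie_v=0$ if $|v|=n$. Then $T_i^*T_j=\delta_{ij}(1-\Pi)$, where $\Pi$ is the projection onto the words of length $n$.

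For $|s|\le\frac12$ let $\beta e_v=(|s|+|v|/2n)e_v$. Let $u=1$ if $s\ge0$. If $s<0$, let $u$ multiply the empty word by $-i$ and fix the other words. Put
$$X_n(s)=\begin{pmatrix}\beta u&2+\re T_2&T_1\\0&i\beta&2+\im T_2\\0&0&-\beta\end{pmatrix}.$$
This is continuous in $s$, and $\|X_n\|\le5$. By the triangular form,
$$(X_n-\beta)(X_n+i\beta)(X_n-i\beta)(X_n+\beta)=0.$$
Since $\|[\beta,T_i]\|\le1/2n$, we get $X_n^4=\beta^4+O(1/n)$. As $0\le\beta\le1$, the sequence $(X_n)$ solves the relation in $\prod A_n/\bigoplus A_n$, where $A_n=C([-\frac12,\frac12],B(H_n^3))$.

Suppose that there are solutions $X_n'\in A_n$ with $\|X_n'-X_n\|\to0$. The eigenvalues of $X_n'(s)$ lie in the union of $\{0\}$ and the four open sectors where $\re z^4>0$. At $s=\pm\frac12$ we have $\beta\ge\frac12$. So for large $n$ every $Y$ on the segment from $X_n(\pm\frac12)$ to $X_n'(\pm\frac12)$ satisfies $\re Y^4>0$. Hence, like $X_n(s)$, the matrix $X_n'(s)$ has no eigenvalue in the sector containing $-i$ at $s=\frac12$, and has one at $s=-\frac12$. Therefore $X_n'(s_n)$ is not invertible for some $s_n$.

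The nonzero space $\ker X_n'(s_n)^4$ reduces $X_n'(s_n)$. Let $x$ be the class of $(X_n(s_n))$ modulo null sequences, and use the same letters as before for the classes of its entries. A limit of the normalized traces on these kernels is a tracial state on $C^*(1,x)$ which vanishes on $x^{*4}x^4$.

Now $x^4=\beta^4$, and $\beta$ is central in $D=M_3(C^*(1,\beta,u,T_1,T_2))$. Also $C^*(1,x)\cap\overline{\beta D}=\overline{\beta C^*(1,x)}$. So the trace descends to the image of $C^*(1,x)$ in $D/\overline{\beta D}$. In this quotient $\Pi=0$, because $\Pi\le2\beta$. Thus $T_1,T_2$ become isometries with orthogonal ranges, while $x$ becomes strictly upper triangular with positive invertible superdiagonal entries. The support projections of $x^{*2}x^2$ and $x^2x^{*2}$ give the diagonal matrix units, and polar decomposition of the superdiagonal entries gives the others. So the image of $C^*(1,x)$ is $M_3(C^*(T_1,T_2))$. This algebra has no tracial state, a contradiction.
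\end{proof}

In the Calkin algebra the critical values cause no obstruction. The reason is that Theorem \ref{voic} provides extra room.

\begin{lemma}\label{main}
Let $t\in Q(H)$ be a solution of \eqref{R} whose spectrum contains no singular point. Then $t$ is accessible.
\end{lemma}

\begin{proof}
Let $\Lambda$ be the set of points of $\Sigma$ which are not free. For each $\lambda\in\Lambda$ take the objects given by Lemmas \ref{nonfree} and \ref{shrink}. We mark them with the index $\lambda$, and omit it when $\lambda$ is fixed. We work in the Calkin algebra of $H\oplus\bigoplus_{\lambda\in\Lambda}(L_\lambda\otimes H)$, with blocks indexed by $0$ and by $\lambda\in\Lambda$. By Theorem \ref{voic} it is enough to show that
$$t_0=t\oplus\bigoplus_\lambda(\pi_\lambda(t)\otimes1)$$
is accessible. We will construct the data of Lemma \ref{second}, with $x_s\to t_0$. The parameters $\sigma,\eps,R$ will be continuous functions of $s$, chosen in this order.

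\smallskip
{\it Step 1. A matrix model.} Fix $\lambda\in\Lambda$ and let $\zeta=e^{2\pi i/k}$. Let $\mathcal M(u,\kappa)$ be the $k\times k$ matrix with diagonal $u,\zeta u,\dots,\zeta^{k-1}u$, with $\kappa$ in the positions $(1,2)$ and $(k,1)$, with $1$ in the positions $(j,j+1)$ for $2\le j<k$, and with zeros elsewhere. Its characteristic polynomial is $z^k-u^k-\kappa^2$. So $\mathcal H=h^{-1}(\mathcal M)$ is holomorphic near $(0,0)$ and
\begin{equation}\label{model}
p(\mathcal H(u,\kappa))=w(1-u^k-\kappa^2).
\end{equation}
We have $\mathcal H(u,0)=h^{-1}(u)\oplus M(u)$ on $\mathbb C\oplus\mathbb C^{k-1}$, where $M(0)$ is similar to $\lambda+J_{k-1}$. Changing $G_s$ by a constant factor, we may assume that $N_s=G_s(M(0)\oplus N')G_s^{-1}$.

Near $z=\lambda$ expand
$$\mathcal H(h(z),\kappa)=\big(z\oplus M(h(z))\big)+\kappa H_1(z)+\kappa^2H_2(z)+\cdots.$$
Conjugation by $(-1)\oplus1$ changes the sign of $\kappa$. Hence $H_1$ is off-diagonal and $H_2$ is block diagonal. Choose polynomial matrices $Z_1^\lambda,Z_2^\lambda$ of the same shapes, congruent to $H_1,H_2$ modulo $m_\lambda^2$, and to $0$ modulo $m_\nu^2$ for all other $\nu\in\Sigma$. Place them in the rows and columns $0,\lambda$ of a matrix on $\mathbb C\oplus\bigoplus_\lambda\mathbb C^{k_\lambda-1}$. For small $\sigma$ and $z$ near $\mathcal L$, put
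$$Y(z,\kappa)=\Big(z\oplus\bigoplus_\lambda M_\lambda(\tilde h_\lambda(z))\Big)+\sum_\lambda\big(\kappa Z_1^\lambda(z)+\kappa^2Z_2^\lambda(z)\big).$$
Then
$$p(Y)=\Big(p\oplus\bigoplus_\lambda w_\lambda(1-\tilde b_\lambda)\Big)+\kappa A_1+\kappa^2A_2+O(\kappa^3).$$
The coefficients have the following properties.

\smallskip
(a) The only nonzero blocks of $A_1$ are in the positions $(\lambda,0)$ and $(0,\lambda)$. They equal $\tilde b_\lambda c_\lambda$ and $\tilde b_\lambda r_\lambda$, where $c_\lambda,r_\lambda$ are holomorphic near $\mathcal L$. Modulo $\Delta$ we have $c_\lambda\equiv\eps c_\lambda^0$ and $r_\lambda\equiv\eps r_\lambda^0$, where $c^0_\lambda,r^0_\lambda$ are polynomial, divisible by $\Delta/m_\lambda$, and independent of the parameters.

(b) The blocks $(\lambda,0)$ and $(0,\lambda)$ of $A_2$ vanish, and modulo $\Delta$
$$A_2\equiv-\Big(\sum_{\lambda\in\Lambda}w_\lambda\varphi_\lambda\Big)\oplus\bigoplus_{\lambda\in\Lambda}(-w_\lambda\varphi_\lambda).$$

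To see this, work near a point $\nu\in\Sigma$. All $Z_j^\lambda$ with $\lambda\ne\nu$ vanish modulo $m_\nu^2$. If $\nu=\lambda\in\Lambda$, then $\tilde h\equiv h$ modulo $m$, so \eqref{model} gives (b). If $\tilde h$ were replaced by $h$, then \eqref{model} would give $A_1\equiv0$ modulo $m^2$. But $\tilde h-h\equiv-\frac{2\eps}kh^{k+1}$ modulo $m^2$, and the square of this difference is divisible by $m^2$. So modulo $m^2$ the matrix $A_1$ is $\eps b$ times a fixed holomorphic matrix. Since $\tilde b\equiv b$ modulo $m^2$, and $\tilde b/m$ has no zeros, (a) follows.

\smallskip
{\it Step 2. The summand $N'$.} Let $d=\deg p$. For small $v$ the roots of $p(z)=w(1-v^{d!})$ are given by holomorphic functions $\rho_1(v),\dots,\rho_d(v)$. Since $p(N')=w$, the operator $N'$ is upper triangular with respect to an orthogonal decomposition of $L'$ into $d$ subspaces, with the scalars $\rho_j(0)$ on the diagonal. Let $y\in B(H)$ be accretive and of small norm, and let $v=y^{1/d!}$ be its principal root. Define $N'(y)$ by replacing the diagonal entries of $N'\otimes1$ with $1\otimes\rho_j(v)$. It is norm continuous in $y$, and $N'(0)=N'\otimes1$. The operators $1\otimes\rho_j(v)$ commute with $N'(y)$, and $\prod_j(N'(y)-1\otimes\rho_j(v))=0$. Hence
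$$p(N'(y))=w(1-1\otimes y).$$

We also need a lift $\hat\beta\in B(H)$ of $\tau^k$, continuous in the parameters, with
$$\|\hat\beta\|\le4\sigma^k,\qquad\|1-(1+2\eps)\hat\beta\|\le1 .$$
The Bartle--Graves theorem gives a continuous lift $\beta'$ of norm at most $2\sigma^k$. Put $g=1-(1+2\eps)\beta'$, and define $\hat\beta$ by $1-(1+2\eps)\hat\beta=g\,\max(1,|g|)^{-1}$. This operator has the required properties, and it is accretive.

Let $\beta_\lambda$ be the image of $1\otimes\hat\beta_\lambda$ in $Q(L_\lambda\otimes H)$. It commutes with $G_{\lambda,s}\otimes1$, and on $\mathbb C^{k-1}\otimes H$ it equals $1\otimes\tau^k$. Moreover
\begin{equation}\label{slack}
f_\lambda:=1-(1-\beta_\lambda)^*(1-\beta_\lambda)\ge2\eps\beta_\lambda^*\beta_\lambda .
\end{equation}

\smallskip
{\it Step 3. The deformation.} Let $\mathbf S=1\oplus\bigoplus(1\otimes S_\lambda)$ and $\mathbf G=1\oplus\bigoplus(G_{\lambda,s}\otimes1)$. Put
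$$y_s(\kappa)=\mathbf G\Big(\mathbf SY(t,\kappa)\mathbf S^{-1}\oplus\bigoplus_\lambda N_\lambda'(\hat\beta_\lambda+\kappa^2)\Big)\mathbf G^{-1}-\kappa^2\sum_{\mu\in\Sigma\setminus\Lambda}p(\mu)Z_\mu ,$$
where the elements $Z_\mu$ from \eqref{free} are placed in the block $(0,0)$.

The element $x_s=y_s(0)$ is block diagonal. Its block $0$ is $t$. Its block $\lambda$ is conjugate by $G_s\otimes1$ to $M(\tau)\oplus N'(\hat\beta)$, so it tends to $N_s\otimes1$ as $\sigma\to0$, uniformly in $\eps$ and $R$. Choose $\sigma(s)$ so small that these blocks have norm less than $1$ and lie within $s$ of $N_s\otimes1$. Then $x_s\to t_0$, and
$$a:=p(x_s)=p(t)\oplus\bigoplus_\lambda w_\lambda(1-\beta_\lambda).$$
So $x_s$ is a solution whose spectrum contains no singular point.

We check \eqref{gain}. The block $(0,0)$ of $y_s(\kappa)-x_s$ is $O(\kappa^2)$, the blocks $(0,\lambda)$ and $(\lambda,0)$ are $O(\kappa)$, and the others are $o(1)$. The blocks $\lambda$ of $F_1(x_s)$ are invertible. So for $i=1$ the estimate \eqref{gain} holds with $\Phi_{1,s}$ a sufficiently negative scalar.

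For $i=2$ write $p(y_s(\kappa))=a+\kappa\mathbf A_1+\kappa^2\mathbf A_2+O(\kappa^3)$. Here
$$\mathbf A_2=\mathbf G\Big(\mathbf SA_2(t)\mathbf S^{-1}\oplus\bigoplus_\lambda(-w_\lambda)\Big)\mathbf G^{-1}-\sum_{\mu\in\Sigma\setminus\Lambda}p(\mu)\partial p_t(Z_\mu).$$
By (a), the nonzero blocks of $\mathbf A_1$ are $\beta_\lambda U_\lambda$ and $V_\lambda\beta_\lambda$, where
$$U_\lambda=(G_{\lambda,s}\otimes1)S_\lambda c_\lambda(t),\qquad V_\lambda=r_\lambda(t)S_\lambda^{-1}(G_{\lambda,s}^{-1}\otimes1).$$
In these formulas $S_\lambda$ acts entrywise, and the column and the row are extended by zero on $L_\lambda'\otimes H$.

Let $\xi=(\xi_0,(\xi_\lambda))$ be a vector in any representation. We have $\beta_\lambda^*(1-\beta_\lambda)=f_\lambda-\beta_\lambda$. By \eqref{slack}, both $\|\beta_\lambda\xi_\lambda\|$ and $\|\beta_\lambda^*(1-\beta_\lambda)\xi_\lambda\|$ are therefore at most $2\eps^{-1/2}\|f_\lambda^{1/2}\xi_\lambda\|$. Hence
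\begin{align*}
2\kappa|\langle\mathbf A_1\xi,a\xi\rangle|&\le\sum_\lambda4\kappa\eps^{-1/2}\|f_\lambda^{1/2}\xi_\lambda\|\big(\|U_\lambda\xi_0\|+\|V_\lambda^*p(t)\xi_0\|\big)\\
&\le\tfrac12\langle F_2(x_s)\xi,\xi\rangle+\frac{16\kappa^2}{\eps}\sum_\lambda\big(\|U_\lambda\xi_0\|^2+\|V_\lambda^*p(t)\xi_0\|^2\big).
\end{align*}
Thus \eqref{gain} holds for $i=2$ with
$$\Phi_{2,s}=-2\re(a^*\mathbf A_2)-\mathbf A_1^*\mathbf A_1-\frac{16}{\eps}\sum_\lambda\big(U_\lambda^*U_\lambda+p(t)^*V_\lambda V_\lambda^*p(t)\big).$$

\smallskip
{\it Step 4. Stationary pairs.} Let $(\omega_1,\omega_2)$ be a nonzero pair stationary at $x_s$. By Lemma \ref{stationary}, $\omega_1=0$. We may assume that $\omega_2$ is a state, and its GNS vector $\xi$ satisfies $\Delta(x_s)\xi=0$.

Thus $\Delta(t)\xi_0=0$. The space $\ker\Delta(t)$ is a sum of eigenspaces of $p(t)$ for unimodular eigenvalues. So it reduces $t$ and is annihilated by $\mathcal J$. Next, $\|1-(1+2\eps)\beta_\lambda\|\le1$, so the spectrum of $1-\beta_\lambda$ can meet the unit circle only at $1$. Hence $\beta_\lambda\xi_\lambda=0$. Consequently, if $\eta$ is the part of $(G_{\lambda,s}^{-1}\otimes1)\xi_\lambda$ corresponding to $\mathbb C^{k_\lambda-1}$, then $\tilde b_\lambda(t)S_\lambda^{-1}\eta=0$, that is, $m_\lambda(t)S_\lambda^{-1}\eta=0$.

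Since $\tilde b_\lambda c_\lambda$ is divisible by $\Delta$, we get $\mathbf A_1\xi=0$. From (b), \eqref{free} and the congruence $p\equiv\sum_{\mu\in\Sigma}p(\mu)\varphi_\mu$ modulo $\Delta$, we get $\mathbf A_2\xi=-a\xi$. Finally, by (a),
$$c_\lambda(t)\xi_0=\eps c^0_\lambda(t)\xi_0,\qquad r_\lambda(t)^*p(t)\xi_0=\eps r^0_\lambda(t)^*p(t)\xi_0,$$
and the first of these vectors is annihilated by $m_\lambda(t)$. By Lemma \ref{shrink}(iii), $\|U_\lambda\xi_0\|$ and $\|V_\lambda^*p(t)\xi_0\|$ are $O(\eps)$. As $\|a\xi\|=1$, we conclude that
$$\omega_2(\Phi_{2,s})\ge2-\eps\,C(s),$$
where $C(s)$ is locally bounded and does not depend on $\eps$, $R$ or $\omega_2$.

Choose $\eps(s)$ with $\eps(s)C(s)<1$, and then $R(s)$ large enough for Lemma \ref{shrink}. Now Lemma \ref{second} gives a path of strict solutions converging to $t_0$.
\end{proof}

\begin{theorem}\label{olsen1}
Let $T\in B(H)$ and let $p$ be a polynomial. Then there is a compact operator $K$ such that
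$$\|p(T+K)\|=\|p(T)\|_e .$$
Moreover, given $C\ge\|T\|_e$, one can also have $\|T+K\|\le C$, provided that no point $\lambda$ of the essential spectrum of $T$ satisfies
$$|\lambda|=C,\qquad|p(\lambda)|=\|p(T)\|_e>0,\qquad\lambda p'(\lambda)/p(\lambda)\in(-\infty,0].$$
\end{theorem}

\begin{proof}
The proviso holds for every $C>\|T\|_e$, so it is enough to prove the second statement. If $p$ is constant, or $C=0$, or $p(T)$ is compact, the statement is trivial or follows from Corollary \ref{polcomp}. Otherwise rescale so that $C=\|p(T)\|_e=1$. The image of $T$ in $Q(H)$ is accessible by Lemma \ref{main}. By Lemma \ref{access} it lifts to a solution of \eqref{R}. The inequality $\|p(T+K)\|\ge\|p(T)\|_e$ always holds.
\end{proof}

The counterexample to the second question rests on an index obstruction, in the spirit of Berg and Olsen \cite{BO}. We first show that two norm conditions force a splitting. Below $\Log$ is the principal branch.

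\begin{lemma}\label{split}
Let $X\in B(H)$ satisfy $\|1-X^3\|\le1$ and $\|1-X^3-X^4\|\le1$. Then $\sigma(X)$ contains no negative number, $\ker X^3$ reduces $X$, and on the orthogonal complement of this kernel $\|\im\Log(1+X)\|\le\pi$.
\end{lemma}

\begin{proof}
The first two statements follow from $\|1-X^3\|\le1$. For the third we may assume that $X$ is injective. For $0\le s\le1$ the operator $b_s=X^3(1+sX)$ is injective, and $\|1-b_s\|\le1$ by convexity. So $b_s$ is accretive with dense range, and the contractions $b_s(b_s+\eps)^{-1}$ tend strongly to $1$ as $\eps\downarrow0$. Therefore
$$\Log(b_1+\eps)-\Log(b_0+\eps)=\int_0^1X(1+sX)^{-1}b_s(b_s+\eps)^{-1}\,ds$$
tends strongly to $\Log(1+X)$. By von Neumann's inequality for $1-b_s$, we have $\|\im\Log(b_s+\eps)\|\le\pi/2$.
\end{proof}

\begin{theorem}\label{olsen2}
Let $p_1=1-z^3$ and $p_2=1-z^3-z^4$. There is a Toeplitz operator $T$ with continuous $3\times3$ matrix symbol such that no compact $K$ satisfies $\|p_j(T+K)\|=\|p_j(T)\|_e$ for both $j=1$ and $j=2$.
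\end{theorem}

\begin{proof}
On the unit circle $\mathbb T$ put
$$s_1=1+6\max(\re z,0),\quad s_2=\tfrac12+\tfrac18\im z,\quad s_3=\tfrac14\max(-\re z,0).$$
Let $T$ be the Toeplitz operator with symbol
$$F=\begin{pmatrix}0&s_1&0\\0&0&s_2\\s_3&0&0\end{pmatrix}.$$
Then $F^3$ is the scalar function $y=s_1s_2s_3$. Where $\re z\ge0$ we have $y=0$, so $p_1(F)=p_2(F)=1$. Where $\re z\le0$ we have $\|F\|=1$ and $0\le y\le1$, so $p_1(F)=1-y$ and $p_2(F)=1-y-yF$ are contractions. Thus $\|p_1(T)\|_e=\|p_2(T)\|_e=1$.

Let $t$ be the image of $T$ in the Calkin algebra. We identify $M_3(C(\mathbb T))$ with the image of the Toeplitz algebra, so that $t=F$. The diagonal entries of $FF^*$ have disjoint ranges, so $C^*(1,t)$ contains the diagonal matrix units. Since $s_1,s_2>0$, it contains all matrix units. The functions $s_1,s_2,s_3$ separate points, so $C^*(1,t)=M_3(C(\mathbb T))$. In particular this algebra contains the unitary $u=z\cdot1$, which has index $-3$.

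Suppose that $X=T+K$ satisfies $\|p_j(X)\|\le1$ for $j=1,2$. Let $e$ be the image of the projection onto $\ker X^3$. By Lemma \ref{split}, $e$ commutes with $C^*(1,t)$, and
$$et^3=0,\qquad\|(1-e)\im\Log(1+t)\|\le\pi .$$
The algebras $eC^*(1,t)$ and $(1-e)C^*(1,t)$ are the quotients of $M_3(C(\mathbb T))$ given by restriction to the spectra of $eu$ and $(1-e)u$ in the respective corners. Since $y(-1)\ne0$, the first spectrum does not contain $-1$. At $z=1$ we have $\Log(1+F)=F-F^2/2$, and the entry $(1,2)$ of its imaginary part has modulus $7/2>\pi$. So the second spectrum does not contain $1$. Hence $u$ has a logarithm in each corner. Then $u$ is an exponential and has index $0$, a contradiction.
\end{proof}

\end{document}
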